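# Invariance of log plurigenera in stable families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all log plurigenera are locally constant in a stable family of semi-log canonical pairs over a reduced base, provided the boundary coefficients are at least 1/2. This bound is sharp. We also prove Kollár's conjectures on base change and on vanishing for log pluricanonical sheaves, in all dimensions and without normality assumptions. Over non-reduced bases, we show that local KSBA stability of a flat family of semi-log canonical pairs with rational coefficients is determined in codimension 2.

## 1. Introduction

### Conventions

We work with separated schemes of finite type over $\mathbb C$. Divisors on a demi-normal scheme have no component in the singular locus.

A *family of slc pairs* $f:(X,\Delta)\to S$ is a flat morphism of pure relative dimension $n\ge1$, together with a sum $\Delta=\sum a_iD_i$ with real $a_i\in(0,1]$. We require two conditions.

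- There is an open subset $j:X^\circ\hookrightarrow X$ whose complement has codimension $\ge2$ in every fibre. On $X^\circ$ the fibres are at worst nodal, and the $D_i$ are effective relative Cartier divisors contained in the smooth locus of $f$.
- Every fibre $(X_s,\Delta_s)$ is semi-log canonical (slc).

For reduced $S$, the family is *locally stable* if $K_{X/S}+\Delta$ is $\mathbb R$-Cartier. It is *stable* if, moreover, $f$ is projective and this divisor is $f$-ample.

For a line bundle $\mathcal L$ on $X^\circ$, we say that $j_*\mathcal L$ *commutes with base change* if it is flat over $S$ and its pull-back by every $S'\to S$ is $j_*\mathcal L_{S'}$. We write
$$\omega_{X/S}^{[m]}\Bigl(\sum b_iD_i\Bigr)=j_*\Bigl(\omega_{X^\circ/S}^{\otimes m}\bigl(\textstyle\sum b_iD_i\bigr)\Bigr).$$
We round term by term, both on $X$ and on the fibres: $\lfloor m\Delta\rfloor=\sum\lfloor ma_i\rfloor D_i$. If all $a_i>1/2$, this is the usual rounding. For coefficient $1/2$ the convention is necessary [Kol18a, ¶13].

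### Previous results

Invariance of plurigenera in smooth families goes back to Siu [Siu98]. For logarithmic versions see [HMX13] and, with rounded-down boundaries and Kähler fibres, [HL26]. These results do not cover the singular and reducible fibres of stable families. For those, the best results known to me are the following. The coefficients $\frac12,\frac23,\frac34,\dots,1$ are called *standard*.

1. For $a_i\ge1/2$, Kollár proved that $\omega^{[m]}_{X/S}(\lfloor m\Delta\rfloor)$ commutes with base change if the generic fibres are normal [Kol18a], or if $n=2$ or the coefficients are standard [Kol18b]. The general case is raised in [Kol18a, Question 8] and predicted in [Kol18b].
2. He proved invariance of the log plurigenera for *standard* coefficients, when the generic fibres are normal [Kol18a, Cor. 3] or $n=2$ [Kol18b, Cor. 2]. The proofs use vanishing of higher cohomology, which can fail for any other coefficient. After [Kol18a, Cor. 3] he asks whether invariance holds more generally.
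3. The required vanishing for slc pairs is [Kol18b, Conjecture 20]. It was known for $\mathbb Q$-Cartier divisors [Fuj14], for normal varieties [Kol18a], and for surfaces [Kol18b].
4. Over non-reduced bases, Kollár and Kovács proved that stability is automatic in codimension $\ge3$ for standard coefficients. They ask about arbitrary KSBA pairs in [KK23, §5].

### New results

**Theorem A (invariance).** *Let $f:(X,\Delta)\to S$ be a stable family over a reduced base, with all $a_i\ge1/2$. For every $m\in\mathbb Z$, the sheaf $f_*\omega_{X/S}^{[m]}(\lfloor m\Delta\rfloor)$ is locally free and compatible with every base change. In particular,*
$$s\longmapsto h^0\bigl(X_s,\omega_{X_s}^{[m]}(\lfloor m\Delta_s\rfloor)\bigr)$$
*is locally constant.*

This goes beyond (2) even for families of klt surfaces.

**Theorem B (base change).** *Let $f:(X,\Delta)\to S$ be locally stable over a reduced base. Let $m,b_i\in\mathbb Z$. Suppose that the numbers $\theta_i=ma_i-b_i$ are non-negative and satisfy*
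$$\sum n_ia_i\le1\ \Longrightarrow\ \sum n_i\theta_i\le1\qquad\text{for all }n_i\in\mathbb Z_{\ge0}.\tag{$*$}$$
*Then $\omega_{X/S}^{[m]}(\sum b_iD_i)$ commutes with base change.*

*In particular, if all $a_i\ge1/2$, then $\omega_{X/S}^{[m]}(\lfloor m\Delta\rfloor-B)$ commutes with base change for every $m\in\mathbb Z$ and every sum $B$ of distinct $D_i$ with $a_i=1$.*

To deduce the last assertion, suppose $\sum n_ia_i\le1$. Either $\sum n_i\le1$, or $\sum n_i=2$ and the coefficients involved equal $1/2$. In the second case the corresponding $\theta_i$ are at most $1/2$. So $(*)$ holds.

**Theorem C (vanishing).** *Let $(X,\Delta)$ be a projective slc pair, $D$ a $\mathbb Z$-divisor, and $0\le\Delta'\le\Delta$. If $D-K_X-\Delta'$ is $\mathbb R$-Cartier and ample, then $H^i(X,\mathcal O_X(D))=0$ for $i>0$.*

Here $D$ need not be $\mathbb Q$-Cartier. Suppose that $K_X+\Delta$ is ample, $m\ge2$, and each coefficient is standard or at least $1-1/m$. Then $\{m\Delta\}\le\Delta$, and we may take $D=mK_X+\lfloor m\Delta\rfloor$ and $\Delta'=\Delta-\{m\Delta\}$. This proves [Kol18b, Conjecture 20].

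**Theorem D (non-reduced bases).** *Let $f:(X,\Delta)\to S$ be a family of slc pairs over any base, with rational $a_i$ of common denominator $q$. Let $Z\subset X$ be closed, of codimension $\ge3$ in every fibre. If the sheaves $\omega_{X/S}^{[m]}(m\Delta)$, $m\in q\mathbb Z$, commute with base change on $X\setminus Z$, then they do so on $X$.*

The other local condition in KSBA stability is K-flatness of the $D_i$, which is already known to be automatic in codimension $\ge3$ [Kol23, 7.5]. Thus Theorem D answers the question of [KK23, §5] for flat families. We do not treat their variant in which $f$ is assumed flat only outside $Z$.

### Sharpness

Fix $0<a<1/2$ and an integer $r>1/a$. On $\mathbb F_2$, with negative section $E$ and fibre $F$, put $D_1=E+F$. Let $D_2\in|-K|$ be general, and let $D_3$ be a sum of $r$ general fibres. Then $\Delta=D_1+D_2+aD_3$ is an snc boundary, and $K+\Delta\sim_{\mathbb R}E+(1+ra)F$ is ample.

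Since $H^1(\mathcal O(D_i))=0$, the pair deforms to a stable pair on $\mathbb P^1\times\mathbb P^1$, where $E+F$ becomes the class of a ruling. We have $2K+\lfloor2\Delta\rfloor\sim2(E+F)$. So the second log plurigenus is 4 on the special fibre and 3 on the general fibre.

### Method

The main obstacle in [Kol18a, Kol18b] is that birational modifications of the components of an slc pair need not glue. We glue only sections, one log canonical centre at a time, by averaging over the normalization.

For Theorem A we run a minimal model program on each component separately. An integrality argument shows that a section on the special fibre acquires no poles during this program.

The small modifications and the multiplicity count behind $(*)$ come from [Kol18a]. The use of minimal models for invariance of plurigenera goes back to [Nak86, HMX13], and lowering coefficients in stable families is studied in [ABIP, MZ]. The trace and splitting arguments adapt ideas of [KK10]. The use of local cohomology in Theorem D follows [KK23].

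## 2. Tools

Let $(X,\Delta)$ be slc, with normalization $\nu:(\bar X,\bar\Delta)\to X$, where $\bar\Delta$ includes the conductor. A *stratum* is the image of an lc centre or of an irreducible component of $\bar X$. For a stratum $V$, let $\partial V$ be the union of the strata properly contained in $V$. Unions of strata carry the reduced structure. A subscript $Y$ on a divisor denotes its birational transform on $Y$.

**(T1) Strata** [Amb03; Fuj14, Thms. 1.2, 1.13; Fuj17, §6.3]. Intersections of strata are unions of strata. Unions of strata are seminormal, and $V\setminus\partial V$ is normal. A Galois quasi-étale cover of an slc pair is slc, and its strata are the components of the preimages of strata [Kol13, §2.3].

**(T2) Adjunction** [Kol16, Cor. 11]. Let $(X,\Delta)$ be lc. Let $R$ be a stratum of a dlt model, with Stein factorization $R\to R^{\rm st}\to X$. Then $R$, with its effective different, is a dlt pair whose strata map onto strata of $X$. The preimage in $R^{\rm st}$ of a stratum of $X$ is a union of images of strata of $R$.

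It follows that, for slc pairs, *$\nu^{-1}$ of a union of strata is a union of strata.* Indeed, the fibres of $\nu$ are the classes of the equivalence relation generated by the involution of the normalized conductor. That involution preserves the different [Kol13, Ch. 5]. By (T2), applied to the components of the conductor, each step of this relation takes unions of strata to unions of strata.

**(T3) Small modifications** [Kol18a, Prop. 19 and Lemma 20, based on HX13]. Let $(X,\Delta)$ be lc, and let $G\ge0$ be a $\mathbb Q$-divisor supported in $\operatorname{Supp}\Delta$. There is a small projective morphism $\pi:Y\to X$ such that $-G_Y$ is $\mathbb Q$-Cartier and $\pi$-ample. It is an isomorphism outside $\operatorname{Supp}G$, and $\pi^{-1}(\operatorname{Supp}G)=\operatorname{Supp}G_Y$. If $c>0$ and $cG\le\Delta$, no stratum of the lc pair $(Y,\Delta_Y-cG_Y)$ lies in $\operatorname{Supp}G_Y$.

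**(T4) Torsion-freeness and vanishing** [Amb03; Fuj17, Ch. 5]. Let $B$ be an snc boundary on a smooth variety $W$. Let $g:W\to Y$ and $Y\to S$ be projective, with $S$ affine. Let $A$ be a Cartier divisor with $A-K_W-B\sim_{\mathbb Q}g^*H$.

Every associated point of $R^kg_*\mathcal O(A)$ is the generic point of the image of a stratum of $(W,B)$. If, relative to $S$, the divisor $H$ is nef and is big on all these images, then $H^i(Y,R^kg_*\mathcal O(A))=0$ for $i>0$.

**(T5) Minimal models** [HH20, Thms. 1.5, 1.7]. Let $(Y,\Gamma)$ be lc and projective over a normal quasi-projective variety. Let $A$ be ample and $\lambda>0$. There is a relative $(K_Y+\Gamma+\lambda A)$-MMP with scaling of $A$ that terminates with a nef model or a Mori fibre space. No $\mathbb Q$-factoriality is required.

We also use an elementary fact about a local Artinian $\mathbb C$-algebra $A$ with residue field $\mathbb C$.

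**(T6)** Let $\Phi$ be an $A$-linear half-exact functor on finite $A$-modules, and suppose that $\Phi(A)\to\Phi(\mathbb C)$ is onto. By induction on length, $\Phi(A)\otimes_AM\to\Phi(M)$ is onto for every $M$. Hence $\Phi$ preserves surjections.

The next criterion is standard; compare [Kol23, Ch. 9].

**Lemma 2.1.** *In a family of slc pairs, let $\mathcal L$ be a line bundle on $X^\circ$. Suppose that $j_*\mathcal L_A\to j_*\mathcal L_s$ is onto for every closed point $s$ and every $A=\mathcal O_{S,s}/\mathfrak m_s^k$. Then $j_*\mathcal L$ commutes with base change.*

*Proof.* By (T6), the left exact functor $M\mapsto j_*(\mathcal L_A\otimes M)$ is exact. Thus the sheaves $j_*\mathcal L_A$ are flat over $A$ and compatible as $k$ varies.

At a closed point $x\in X_s$, the limit of their completions is a finite $\widehat{\mathcal O}_{X,x}$-module $F$. It is flat over $\mathcal O_{S,s}$, with $S_2$ closed fibre. The map $(j_*\mathcal L)^\wedge_x\to F$ is an isomorphism outside a closed set $B$ that meets the closed fibre in codimension $\ge2$.

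By flatness, $F$ and $\widehat{\mathcal O}_{X,x}$ have depth $\ge2$ along $B$. So does $(j_*\mathcal L)^\wedge_x$, because $j_*\mathcal L$ is the dual of a coherent extension of $\mathcal L^{-1}$. Hence the map is an isomorphism.

Thus $j_*\mathcal L$ is flat with $S_2$ fibres. After any base change, such a sheaf equals $j_*$ of its restriction to $X^\circ$. ∎

## 3. Sections along strata

**Set-up.** Let $(X,\Delta)$ be a quasi-projective slc pair and $D$ a $\mathbb Z$-divisor. Suppose that
$$\Delta=\Lambda+\sum a_iD_i,\qquad \Theta=\sum\theta_iD_i,\qquad L=D+\Theta .$$
Here $\Lambda\ge0$ is a $\mathbb Q$-divisor, the $D_i$ are effective $\mathbb Z$-divisors, and $a_i,\theta_i$ are positive rational numbers satisfying $(*)$. We assume that $NL$ is Cartier for some $N\ge2$, and put $T=\operatorname{Supp}\Theta$. These data pull back to $\bar X$, with the conductor added to $\Lambda$.

If $u$ is a local section of $\mathcal O_X(D)$, then $u^N$ is a section of $\mathcal O_X(NL)$ that vanishes on $T$. Locally write $NL=\operatorname{div}\phi$, and form the cyclic cover
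$$\tilde X=\operatorname{Spec}_X\bigoplus_{k=0}^{N-1}\mathcal O_X(kD)\,y^k,\qquad y^N=\phi .$$
The sheaf $\mathcal O_X(D)$ is the weight one part of $\mathcal O_{\tilde X}$ for the action of $\mu_N$. For closed $Z\subset X$, let $\tilde Z$ be its reduced preimage.

Over $X\setminus T$ the cover is quasi-étale, so (T1) applies there. Every function of nonzero weight vanishes on $\tilde T$, so $\mu_N$ acts trivially on $\tilde T$.

For a union of strata $Z$ we define two sheaves, which do not depend on $\phi$.

- $\mathcal I_Z\subset\mathcal O_X(D)$ consists of the sections $u$ with $u^N|_Z=0$. Thus $\mathcal O_X(D)/\mathcal I_Z$ is the weight one part of $\mathcal O_{\tilde Z}$.
- $\mathcal E_Z$ consists of the sections $\sigma$ of $\mathcal O_X(D)/\mathcal I_Z$ defined away from $T$ such that $\sigma^N$, extended by zero on $T$, is a continuous section of $\mathcal O_X(NL)|_Z$ in the classical topology.

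Regular functions on a seminormalization are the continuous functions that are rational on every component. Since $\tilde Z\setminus\tilde T$ is seminormal, $\mathcal E_Z$ is the weight one part of the structure sheaf of the seminormalization of $\tilde Z$. In particular, it is coherent. Its sections restrict to smaller unions of strata, pull back to $\bar X$, and glue when they agree on intersections.

Condition $(*)$ implies that the coefficients of $\Theta$ are at most 1. Along a component $P$ of $T$, the inequality $\operatorname{ord}_Pu+\operatorname{mult}_PL>0$ therefore implies $\operatorname{ord}_Pu+\operatorname{mult}_PD\ge0$. Since $\mathcal O_X(D)$ is $S_2$, we obtain
$$\mathcal E_X=\mathcal O_X(D).$$

For a stratum $V$, put $\mathcal G_V=\ker(\mathcal E_V\to\mathcal E_{\partial V})$. If $V$ is minimal among the strata not contained in $Z$, then $V\cap Z=\partial V$ and
$$\mathcal G_V=\ker(\mathcal E_{Z\cup V}\to\mathcal E_Z).\tag{1}$$

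**Lemma 3.1 (averaging).** *Let $Z$ and $V$ be as in (1), and let $\bar V$ be a stratum of $\bar X$ mapping onto $V$.*

*(a) If the pull-back of $\sigma\in H^0(\mathcal E_Z)$ extends to a section of $\mathcal E_{\bar X}$, then $\sigma$ extends to a section of $\mathcal E_{Z\cup V}$.*

*(b) The map $\mathcal G_V\to\nu_*\mathcal G_{\bar V}$ has a left inverse.*

*Proof.* If $\mathcal I_V=\mathcal O_X(D)$, then $\mathcal E_V=\mathcal E_{\partial V}=0$, and both claims are clear.

Otherwise, choose a local section $u$ such that $u^N$ is nonzero at the generic point of $V$. Near that point $\tilde X\to X$ is a $\mu_N$-torsor. A section $w$ of $\mathcal E_{\bar V}$ is generically $cu$ with $c\in\mathbb C(\bar V)$. Define
$$\operatorname{av}(w)=\frac{\operatorname{Tr}_{\mathbb C(\bar V)/\mathbb C(V)}(c)}{[\mathbb C(\bar V):\mathbb C(V)]}\;u .$$
This is independent of $u$ and $\phi$.

As a rational function on $\tilde V$, its value at a general point is the mean of the values of $w$ on a fibre of the finite map $\widetilde{\bar V}\to\tilde V$. It is therefore locally bounded. Hence it is regular on $\tilde V\setminus(\tilde Z\cup\tilde T)$, which is normal by (T1).

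Suppose that $w$ agrees with the pull-back of $\sigma$ over $Z$. Let $x\in\tilde V\cap(\tilde Z\cup\tilde T)$. Then $w$ is constant on the fibre over $x$. Its value is $\sigma(x)$ if $x\in\tilde Z$, and 0 if $x\in\tilde T$. By properness and continuity, $\operatorname{av}(w)$ tends to this value at $x$.

Thus $\operatorname{av}(w)$ and $\sigma$ glue to a continuous rational function of weight one. This proves (a). Taking $\sigma=0$ shows that $\operatorname{av}$ is the left inverse required in (b). ∎

## 4. Two lemmas on normal pairs

**Lemma 4.1 (lifting).** *Let $(Y,\Gamma)$ be an irreducible lc $\mathbb Q$-pair, projective over an affine scheme $S$. Let $D$ be a $\mathbb Z$-divisor with $ND$ Cartier. Suppose that, relative to $S$, the divisor $D-K_Y-\Gamma$ is nef and is big on every stratum. Let $Z\subsetneq Y$ be a possibly empty union of strata, and define $\mathcal I_Z$ using $\Theta=0$.*

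*(a) $H^i(Y,\mathcal I_Z)=0$ for $i>0$.*

*(b) Let $U\subset Y$ be an open set meeting every stratum, and let $\sigma\in H^0(U,\mathcal O(D)/\mathcal I_Z)$. Suppose that $\sigma^N$ extends to a regular section of $\mathcal O(ND)$ on the normalization of $Z$. Then $\sigma$ lifts to $H^0(Y,\mathcal O(D))$.*

*Proof.* Take a projective log resolution $g:W\to Y$. Write $K_W+\Gamma_W=g^*(K_Y+\Gamma)$ and $M=g^*D$. We arrange that the preimage of every stratum other than $Y$ is a divisor. We also arrange that these divisors, the exceptional locus, $\Gamma_W$ and $M$ together have snc support.

Let $E$ be the sum of the prime divisors that have coefficient 1 in $\Gamma_W$ and integral coefficient in $M$. Put
$$A=\lceil M-\Gamma_W\rceil+E,\qquad B=A-M+\Gamma_W .$$
Checking coefficients shows that $B$ is a boundary and
$$\lfloor B\rfloor=E,\qquad A\ge\lfloor M\rfloor,\qquad g_*A=D,\qquad A-K_W-B=g^*(D-K_Y-\Gamma).$$
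In particular, $g_*\mathcal O(A)=\mathcal O(D)$.

Let $E_Z$ be the part of $E$ that maps into $Z$. By the choice of $g$, a stratum of $\Gamma_W^{=1}$ that maps into a stratum $V\ne Y$ lies in a component of $\Gamma_W^{=1}$ that maps into $V$. This has two consequences. No stratum of $(W,B-E_Z)$ maps into $Z$. Also, every component of $Z$ is the image of a component of $\Gamma_W^{=1}$.

Let $P$ be a component of $\Gamma_W^{=1}$ and $u$ a section of $\mathcal O(D)$. Then $u^N$ vanishes on $g(P)$ exactly when $\operatorname{ord}_Pu+\operatorname{mult}_PM>0$. This is automatic if $P\not\subset E$. Therefore
$$\mathcal I_Z=g_*\mathcal O(A-E_Z),$$
and (a) follows from (T4).

By (T4), the connecting map $g_*\mathcal O_{E_Z}(A)\to R^1g_*\mathcal O(A-E_Z)$ is zero, since its source is supported on $Z$. Hence
$$\mathcal O(D)/\mathcal I_Z=g_*\mathcal O_{E_Z}(A).$$
In (b), we may thus view $\sigma$ as a section of $\mathcal O_{E_Z}(A)$ over $g^{-1}(U)$. This open set meets every stratum of $E_Z$.

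Let $P$ be a component of $E_Z$ with $\sigma|_P\ne0$. The section $\sigma^N$ is locally bounded on $Z$, so it pulls back to a regular section of $\mathcal O_P(NM)$. Moreover,
$$\operatorname{div}(\sigma|_P)=\tfrac1N\operatorname{div}(\sigma^N|_P)+(A-M)|_P .$$
The left side is integral, and all coefficients on the right exceed $-1$. So $\sigma|_P$ has no poles.

Thus $\sigma$ is regular in codimension one on the Cohen–Macaulay scheme $E_Z$, and extends to all of $E_Z$. By (a), it lifts to $Y$. ∎

We say that the set-up of §3 is *pluricanonical* if $X$ is projective over an affine scheme $S$, the divisor $K_X+\Delta$ is ample, and, for some $m\ge2$,
$$L=m(K_X+\Delta),\qquad a_i\ge\tfrac12,\qquad \theta_i=\{ma_i\}.$$
In this case $b_i=\lfloor ma_i\rfloor$ satisfies $b_i\ge1$ and $2b_i\ge m-1$.

The next lemma is the main use of the hypotheses on the coefficients.

**Lemma 4.2 (no poles).** *In the set-up of §3, let $X$ be normal, irreducible and projective over an affine scheme $S$. Let $X\dashrightarrow Y$ be a birational contraction over $S$, with $Y$ normal and projective over $S$. Suppose that it restricts to an open immersion on $U\subset X\setminus T$. Assume that $D_Y$ and $\Theta_Y$ are $\mathbb Q$-Cartier, and that $(Y,\Delta_Y-c\Theta_Y)$ is lc for some rational $c>0$ with all $c\theta_i<a_i$.*

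*Let $V$ be a stratum of $X$ meeting $U$, let $V_Y$ be its transform, and let $\sigma\in H^0(\mathcal E_V)$. Assume one of the following.*

*(L) The inverse map $Y\to X$ is a small morphism.*

*(G) The set-up is pluricanonical, and every stratum in $V$ on which $\sigma$ is not identically zero meets $U$.*

*Then $\sigma^N|_{V\cap U}$ extends to a regular section of $\mathcal O(ND_Y)$ on the normalization of $V_Y$.*

*Proof.* Assume $\sigma\neq0$. Regularity can be checked locally on $Y$ and after proper surjective pull-back.

By repeated use of (T3), we may assume that all $D_{i,Y}$ are $\mathbb Q$-Cartier. This does not change $U$. Then $(Y,\Lambda_Y)$ is lc, and $V_Y$ is one of its strata.

Locally on $Y$, take a Galois quasi-étale cover on which $D_Y$ and all $D_{i,Y}$ become Cartier. Take a dlt model of the pull-back of $(Y,\Lambda_Y)$, and let $R$ be a stratum of this model that maps onto $V_Y$.

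The section $\sigma$ pulls back to a rational section of the line bundle on $R$ defined by $D_Y$. Fix a prime divisor $P\subset R$, and let $k\in\mathbb Z$ be the order of this section along $P$. We must prove that $k\ge0$.

Choose a log resolution $W$ of the dlt model that is an isomorphism at the generic point of $R$ and has morphisms $p:W\to X$ and $q:W\to Y$. We identify $R$ and $P$ with their transforms on $W$. Put
$$E=q^*(K_Y+\Delta_Y)-p^*(K_X+\Delta).$$
In case (L), $E=0$. In case (G), $E\ge0$ by the negativity lemma on a common resolution of $X$ and $Y$, because $K_X+\Delta$ is nef and $X\dashrightarrow Y$ extracts no divisors. Neither $E$ nor any $q^*D_{i,Y}$ contains $R$.

Define the following numbers.

- $n_i=\operatorname{mult}_P(q^*D_{i,Y}|_R)$, a non-negative **integer**.
- $e=\operatorname{mult}_P(E|_R)\ge0$.
- $\delta\ge0$, the coefficient of $P$ in the different on the dlt stratum $R$.
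- $\mu$, where $N\mu$ is the order along $P$ of $\sigma^N$ as a section of $p^*\mathcal O(NL)|_R$.

Since $\sigma^N$ is continuous on $V$, we have $\mu\ge0$. Moreover, $\mu>0$ exactly when $\sigma^N$ vanishes on $p(P)$.

The crepant pull-back of $(X,\Delta)$ to $W$ is sub-lc, and we may assume that its boundary has snc support. Adjunction to $R$ gives
$$\delta+\sum n_ia_i-e\le1.\tag{2}$$
If equality holds, then $P$ is an lc centre of this pull-back. In that case $\overline{p(P)}$ is a stratum of $(X,\Delta)$.

*Case (L).* Here $k=\mu-\sum n_i\theta_i$. If all $n_i=0$, we are done. Otherwise $p(P)\subset T$, so $\mu>0$. By (2) and $(*)$, we have $\sum n_i\theta_i\le1$. Thus $k>-1$, and so $k\ge0$.

*Case (G).* Here $k=\mu+me-\sum n_i\theta_i$. If $\sum n_i\le1$, then $k>-1$, because $\theta_i<1$. If $\sum n_i\ge2$, then (2) gives
$$k\ \ge\ \mu+m\delta+\sum n_ib_i-m\ \ge\ -1.$$
Suppose that $k=-1$. Then $\mu=0$ and equality holds in (2). So $\overline{p(P)}$ is a stratum on which $\sigma$ is not identically zero. By hypothesis it meets $U$.

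The generic point of $P$ therefore lies over $U$, which is disjoint from all $D_{i,Y}$. This forces all $n_i=0$, a contradiction. Hence $k\ge0$. ∎

## 5. Local extension, base change and vanishing

**Theorem 5.1.** *In the set-up of §3, the map $\mathcal O_X(D)\to\mathcal E_Z$ is surjective for every union of strata $Z$. Thus $\mathcal E_Z=\mathcal O_X(D)/\mathcal I_Z$.*

*Proof.* We may assume that $X$ is affine. Let $\sigma\in H^0(\mathcal E_Z)$.

First suppose that $X$ is normal and irreducible, and that $Z\ne X$. Apply (T3) to $\Theta$, obtaining $\pi:Y\to X$. For a small rational $c>0$, put $\Gamma=\Delta_Y-c\Theta_Y$. Every stratum of $(Y,\Gamma)$ meets $U=X\setminus T$. Also,
$$D_Y-K_Y-\Gamma=\pi^*(L-K_X-\Delta)-(1-c)\Theta_Y$$
is ample over $X$. The closure $Z_Y$ of $Z\cap U$ is a union of strata of $(Y,\Gamma)$. By Lemmas 4.2(L) and 4.1(b), with $S=X$, the section $\sigma$ lifts to
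$$H^0(Y,\mathcal O(D_Y))=H^0(X,\mathcal O(D)).$$

In general, $\nu^{-1}(Z)$ is a union of strata. By the normal case, the pull-back of $\sigma$ extends to $\bar X$. Lemma 3.1(a) then extends $\sigma$ over one more stratum of $X$. Repeating this finitely many times gives a section of $\mathcal E_X=\mathcal O_X(D)$. ∎

### Proof of Theorem B

Let $\mathcal L=\omega_{X^\circ/S}^{\otimes m}(\sum b_iD_i)$.

*Step 1: a smooth base.* Suppose that $S$ is smooth. Work near the fibre $X_0$ over a closed point $0$. Choose local coordinates $t_1,\dots,t_d$ at $0$, and put $H=\sum\operatorname{div}_X(t_k)$.

By [Kol23, Thm. 4.54], local stability near $X_0$ is equivalent to $(X,H+\Delta)$ being slc there. By (T1), $X_0$ is a union of strata of this pair. Put
$$D=m(K_X+H)+\sum b_iD_i,\qquad\Theta=\sum\theta_iD_i .$$
After shrinking $S$, we have $\mathcal O_X(D)\cong j_*\mathcal L$.

We may replace $\Delta$ and $\Theta$ by nearby rational divisors with the same supports. Indeed, the slc condition and the condition that $D+\Theta$ be $\mathbb R$-Cartier are rational polyhedral. The finite set of vectors $(n_i)$ with $\sum n_ia_i\le1$ does not grow under a small perturbation of the $a_i$. On that set, $(*)$ imposes rational linear inequalities on the $\theta_i$.

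Absorb $H$ and the terms with $\theta_i=0$ into $\Lambda$. We are now in the set-up of §3.

*Step 2: sections on the fibre.* We claim that there is an inclusion
$$j_*\mathcal L_0\subset\mathcal E_{X_0},\tag{3}$$
compatible with restriction from $\mathcal O_X(D)$. Let $\sigma$ be a local section of $j_*\mathcal L_0$.

Over $X\setminus T$, the pull-back of $(X,H+\Delta)$ to $\tilde X$ is slc. By [Kol23, Thm. 4.54] again, its scheme-theoretic fibre over $0$ is reduced and $S_2$. Hence $\sigma$ extends to a regular function of weight one on $\tilde X_0\setminus\tilde T$.

Since $X_0$ is $S_2$, the section $\sigma^N$ extends to a regular section of $\mathcal O(NL)|_{X_0}$. It vanishes on $T\cap X_0^\circ$. Every component of $T\cap X_0$ has dimension at least $n-1$, so $T\cap X_0^\circ$ is dense in $T\cap X_0$. Thus $\sigma^N$ vanishes on $T\cap X_0$. This proves (3).

By Theorem 5.1, $j_*\mathcal L\to j_*\mathcal L_0$ is onto. This map factors through every infinitesimal thickening of the fibre. Lemma 2.1 now proves the theorem for smooth $S$.

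*Step 3: a reduced base.* By [Kol18a, Prop. 16], it suffices to check the assertion after every base change to the spectrum of a discrete valuation ring. Such a morphism lifts to a resolution $S'$ of the closure of its image. The assertion holds over $S'$, hence over the valuation ring. ∎

### Proof of Theorem C

Put $\Theta=\Delta-\Delta'$. By rational approximation, we may assume that $\Delta$ and $\Theta$ are $\mathbb Q$-divisors. Take the $D_i$ to be the prime components of $\Theta$. Then $\theta_i\le a_i$, so $(*)$ holds.

Suppose first that $X$ is normal and irreducible. Apply (T3) to $\Theta$, and put $\Gamma=\Delta_Y-\Theta_Y$. The divisor $D_Y-K_Y-\Gamma$ is the pull-back of an ample divisor, and $\pi$ is birational on every stratum of $(Y,\Gamma)$.

Let $Z\ne X$ be a union of strata, and let $Z_Y$ be the closure of $Z\setminus T$. Then $\pi_*\mathcal I_{Z_Y}=\mathcal I_Z$. Lemma 4.1(a), applied over affine open subsets of $X$ and over a point, gives
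$$R^i\pi_*\mathcal I_{Z_Y}=0,\qquad H^i(Y,\mathcal I_{Z_Y})=0\qquad(i>0).$$
So $\mathcal I_Z$ has no higher cohomology. The same is trivially true of $\mathcal I_X=0$. By Theorem 5.1, $\mathcal G_V=\mathcal I_{\partial V}/\mathcal I_V$, so $\mathcal G_V$ has no higher cohomology either.

For slc $X$, Lemma 3.1(b) gives the same conclusion for every $\mathcal G_V$. By (1) and Theorem 5.1, $\mathcal O_X(D)$ is an iterated extension of the sheaves $\mathcal G_V$. ∎

## 6. Invariance of log plurigenera

A global section on a union of strata need not extend to $X$. For example, take $\mathbb P^1$ with three points of coefficients $1,\frac12+\epsilon,\frac12+\epsilon$, with $m$ odd and $\epsilon$ small. Then $\deg D=-1$, so a nonzero value at the first point does not extend.

The next proposition shows that forced vanishing on certain strata is the only obstruction. It also shows that sections on a fibre satisfy this vanishing automatically.

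**Proposition 6.1.** *Assume that the set-up is pluricanonical, $X$ is normal and irreducible, and $S$ is smooth. There is a union of strata $\mathcal B\subset X$ with the following properties.*

*(a) If $Z\supset\mathcal B$ is a union of strata, every $\sigma\in H^0(\mathcal E_Z)$ that vanishes on $\mathcal B$ lifts to $H^0(X,\mathcal O(D))$.*

*(b) Suppose that a closed point $0\in S$ is cut out by functions $t_k$ with $\sum\operatorname{div}_X(t_k)\le\Lambda$. Then every $\sigma\in H^0(\mathcal E_{X_0})$ vanishes on $\mathcal B\cap X_0$.*

*Proof.* **The program.** We use the same letters for divisors and their transforms. Apply (T3) to $\Theta$, obtaining $Y_0\to X$. Put
$$\Gamma=\Delta-\tfrac1m\Theta=\Lambda+\sum\tfrac{b_i}{m}D_i,\qquad A=L-\epsilon\Theta ,$$
where $\epsilon>0$ is small and rational. Then $(Y_0,\Gamma)$ is lc, $D=m(K_{Y_0}+\Gamma)$, and $A$ is ample on $Y_0$.

Fix a rational number $0<\lambda<1/m^2$. By (T5), there is a terminating $(K+\Gamma+\lambda A)$-MMP over $S$ with scaling of $A$:
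$$Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_l=Y.$$
Every contracted ray is $A$-positive, and hence $D$-negative. Over the base of each contraction, $D$ and $A$ are $\mathbb Q$-linearly equivalent to multiples of $K+\Gamma+\lambda A$. Therefore $D$, $A$ and $\Theta$ remain $\mathbb Q$-Cartier. Each step is also a step of a $(K+\Gamma)$-MMP. In particular, $(Y_j,\Gamma)$ is lc and
$$H^0(Y_j,\mathcal O(D))=H^0(X,\mathcal O(D)).$$

Let $\operatorname{Ex}_j\subset Y_j$ be the union of the curves contracted at step $j$. Put
$$U_0=X\setminus T,\qquad U_{j+1}=U_j\setminus\operatorname{Ex}_j .$$
Then $U_j$ is open in both $X$ and $Y_j$.

Every stratum of $(Y_j,\Gamma)$ meets $U_j$. For $j=0$, this is (T3). The inductive step follows because discrepancies strictly increase for divisors centred in $\operatorname{Ex}_j$ [KM98, Lemma 3.38]. Since $\Gamma=\Delta$ on $U_j$, the strata of $(Y_j,\Gamma)$ are exactly the transforms of the strata of $(X,\Delta)$ that meet $U_j$.

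If the program ends with a nef model, put $U=U_l$. If it ends with a Mori fibre space, then $\operatorname{Ex}_l=Y_l$, and we put $U=U_{l+1}=\emptyset$. Let $\mathcal B$ be the union of the strata of $X$ that do not meet $U$.

**Proof of (b).** We show by induction that every stratum in $X_0$ on which $\sigma$ is not identically zero meets $U_j$. This is clear for $j=0$.

Assume it for $j$. No divisors have been extracted, so $\sum\operatorname{div}_{Y_j}(t_k)\le\Gamma$. Hence the fibre $(Y_j)_0$ is a union of strata. Its components are transforms of strata in $X_0$. By Lemma 4.2(G), with $c=1/m$, the section $\sigma^N$ is a regular section of $\mathcal O(ND)$ on the normalization of $(Y_j)_0$.

Let $x\in U_j\cap(Y_j)_0\cap\operatorname{Ex}_j$. There is a contracted curve $C$ through $x$. It lies in $(Y_j)_0$, because the contraction is over $S$. Choose a curve in the normalization of $(Y_j)_0$ that maps onto $C$. Since $D\cdot C<0$, the section $\sigma^N$ vanishes on that curve. Thus $\sigma^N(x)=0$.

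So a stratum on which $\sigma$ is not identically zero also meets $U_{j+1}$. This completes the induction and proves (b).

**Proof of (a).** We may assume $Z\ne X$. Then the program ends with a nef model. Because it is a program with scaling, the divisor
$$H=K_Y+\Gamma+\lambda'A$$
is nef for every rational $\lambda'>\lambda$ sufficiently close to $\lambda$. Choose such a $\lambda'<1/m^2$.

On the normalized graph of $Y_0\dashrightarrow Y$, the pull-back of $A_Y$ exceeds that of $A_{Y_0}$ by an effective divisor supported outside $U$. This follows from the negativity lemma. Thus $A_Y$ is big over $S$ on every subvariety that meets $U$. So is
$$H=(K_Y+\Gamma+\lambda A)+(\lambda'-\lambda)A.$$

Using $K_Y+\Gamma=D/m$ and $A=D+(1-\epsilon)\Theta$, we find
$$D=K_Y+(\Gamma-\eta\Theta)+\kappa H,\qquad \kappa=\frac{m-1}{1+m\lambda'}>0,\qquad \eta=\kappa\lambda'(1-\epsilon)<\frac1m .$$
Since $b_i\ge1$, the divisor $\Gamma-\eta\Theta$ is effective. The pair $(Y,\Gamma-\eta\Theta)$ is lc and has the same strata as $(Y,\Gamma)$.

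Let $Z_Y$ be the closure of $Z\cap U$ in $Y$. Since $\sigma$ vanishes on $\mathcal B$, Lemma 4.2(G) applies to every component of $Z_Y$. By Lemma 4.1(b), there is a section
$$u\in H^0(Y,\mathcal O(D))=H^0(X,\mathcal O(D))$$
that agrees with $\sigma$ on $Z\cap U$. By continuity, it agrees with $\sigma$ on every stratum in $Z$ that meets $U$.

Finally, $u^N$ vanishes on $T$. It also vanishes on each $U_j\cap\operatorname{Ex}_j$, because the contracted curves are $D$-negative. So it vanishes on $X\setminus U$, which contains $\mathcal B$. Hence $u$ agrees with $\sigma$ on all of $Z$. ∎

### Proof of Theorem A

Put $F=\omega_{X/S}^{[m]}(\lfloor m\Delta\rfloor)$. By Theorem B, it is flat, with fibres $F_s=\omega_{X_s}^{[m]}(\lfloor m\Delta_s\rfloor)$. By Grauert's theorem, it suffices to prove that $h^0(F_s)$ is locally constant. Resolving the irreducible components of $S$, we may assume that $S$ is smooth.

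*The case $m\ge2$.* Fix a closed point $0$, and shrink $S$ to an affine neighbourhood of it. As in the proof of Theorem B, add $\sum\operatorname{div}_X(t_k)$ to the boundary. Perturb the $a_i$ to rational numbers, preserving the slc condition, ampleness, the inequalities $a_i\ge1/2$, and the integers $\lfloor ma_i\rfloor$. We obtain a pluricanonical set-up with $\mathcal O_X(D)\cong F$.

Apply Proposition 6.1 to each component of $\bar X$. Let $\mathcal B\subset X$ be the union of the images of the resulting sets.

Let $\sigma\in H^0(X_0,F_0)$. By (3), it is a section of $\mathcal E_{X_0}$. By Proposition 6.1(b), it vanishes on $\mathcal B\cap X_0$. We can therefore extend it by zero to $X_0\cup\mathcal B$.

Suppose that it has been extended further to a union of strata $Z\ne X$. By Proposition 6.1(a), its pull-back extends to $\bar X$. By Lemma 3.1(a), it then extends over one more stratum of $X$. After finitely many steps we obtain a section of $F$ that restricts to $\sigma$.

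Thus $H^0(X,F)\to H^0(X_0,F_0)$ is onto. By cohomology and base change, $h^0(F_s)$ is constant near $0$.

*The case $m=1$.* We use the argument of Du Bois and Jarraud. Put $B=\lfloor\Delta\rfloor$. By Theorem B, $\mathcal O_X(-B)$ commutes with base change. The pair $(X_s,B_s)$ is Du Bois [KK10; Kol13, Ch. 6]. Hence
$$H^i_c(X_s\setminus B_s,\mathbb C)\longrightarrow H^i(X_s,\mathcal O(-B_s))$$
is onto. This map factors through $H^i(X_A,\mathcal O(-B_A))$ for every Artinian thickening $A$ of $s$.

By formal functions and cohomology and base change, every $h^i(\mathcal O(-B_s))$ is locally constant. By duality, so is $h^0(\omega_{X_s}(B_s))=h^n(\mathcal O(-B_s))$.

*The case $m\le0$.* For $m=0$, the number $h^0(\mathcal O_{X_s})$ is locally constant because the fibres are reduced. For $m<0$ there are no nonzero sections, since $K_{X_s}+\Delta_s$ is ample. ∎

## 7. Non-reduced bases

We use the degree zero part $\underline\Omega^0_Y$ of the Du Bois complex, and its version $\underline\Omega^0_{Y,\Sigma}$ for pairs [Kol13, Ch. 6]. It depends only on the seminormalization of $Y_{\rm red}$, whose structure sheaf is its $\mathcal H^0$. It satisfies descent for abstract blow-ups. It also has a functorial model [HJ14], so we can take weight spaces for finite group actions.

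The injectivity theorem of Kovács and Schwede, in the non-reduced form of [MSS17, Lemma 3.2], says by local duality that
$$H^i_y(\mathcal O_Y)\longrightarrow H^i_y(\underline\Omega^0_Y)\quad\text{is surjective}\tag{4}$$
for every scheme $Y$, closed point $y$, and integer $i$.

Return to the set-up of §3, with $NL=\operatorname{div}\phi$. Let $\underline{\mathcal E}_Z$ and $\underline{\mathcal G}_V$ be the weight one parts of $\underline\Omega^0_{\tilde Z}$ and $\underline\Omega^0_{\tilde V,\widetilde{\partial V}}$, viewed on $X$. Their zeroth cohomology sheaves are $\mathcal E_Z$ and $\mathcal G_V$. Closed subsets of $\tilde T$ contribute nothing in weight one.

**Theorem 7.1.** *If $\Theta\le\Delta$, then $\mathcal E_Z\to\underline{\mathcal E}_Z$ is a quasi-isomorphism for every union of strata $Z$.*

*Proof.* The question is local. We first give two criteria.

(i) It suffices that $\mathcal E_Z\to\underline{\mathcal E}_Z$ have a left inverse. Indeed, by (4) and Theorem 5.1, the map is then bijective on all local cohomology groups at closed points. Its cone is therefore zero.

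(ii) It suffices that $\mathcal G_V\to\underline{\mathcal G}_V$ have a left inverse for every stratum $V$. To see this, add one stratum at a time, as in (1). If the assertion holds for $Z$, then $\mathcal E_{Z\cup V}\to\underline{\mathcal E}_{Z\cup V}$ and $\mathcal G_V\to\underline{\mathcal G}_V$ have the same cone $C$. The boundary map $C\to\mathcal E_{Z\cup V}[1]$ factors through the zero map $C\to\mathcal G_V[1]$. So (i) applies.

*Step 1: $X$ is normal and $D$ is Cartier.* We may assume that $D=0$ and $K_X+\Delta\sim_{\mathbb Q}0$. Put $\Gamma=\Delta-\Theta$. We verify (ii). Strata in $T$ contribute zero, and the other strata are exactly those of $(X,\Gamma)$.

Let $V$ be such a stratum. Then $\mathcal G_V\cong J$, where $J\subset\mathcal O_V$ is the ideal of the union $Z_1$ of the smaller strata of $(X,\Gamma)$ in $V$.

On a dlt model of $(X,\Gamma)$, choose a stratum $(R_0,\Gamma_0)$ that is minimal among those dominating $V$. Take a log resolution $R\to R_0$, with induced map $h:R\to V$. Let $\Gamma_R$ be the crepant pull-back of $\Gamma_0$, and let $\Theta_R=h^*(\Theta|_V)$. We may assume that they have snc support together. By adjunction, the coefficients of $\Gamma_R+\Theta_R$ are at most 1. By minimality, $\Gamma_R^{=1}$ maps into $Z_1$.

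As in [KK10], the natural map
$$J\longrightarrow Rh_*\mathcal O_R(-\lfloor\Gamma_R\rfloor)\tag{5}$$
has a left inverse. Here is the argument. We have $-\lfloor\Gamma_R\rfloor\sim_{\mathbb Q}K_R+\{\Gamma_R\}$. Kollár's decomposition theorem [Kol86, Thm. 3.1], applied to a cyclic cover, therefore splits off $\mathcal H^0$ from the target of (5).

Sections of this $\mathcal H^0$ are functions on $R_0$ that vanish on $\lfloor\Gamma_0\rfloor$. By (T2), on the Stein factorization they vanish on the whole preimage of $Z_1$. Their normalized traces lie in $J$, by (T1) and the continuity argument of Lemma 3.1. This gives the left inverse.

Let $\Sigma$ be the reduced divisor $\Gamma_R^{=1}\cup\operatorname{Supp}\Theta_R$. Let $\tilde R$ be the normalized cover $y^N=\phi$ of $R$. The pair $(\tilde R,\tilde\Sigma)$ is toroidal, hence Du Bois. The weight one part of the ideal of $\tilde\Sigma$ is $\mathcal O_R(\lceil\Theta_R\rceil-\Sigma)$.

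The bound on $\Gamma_R+\Theta_R$ gives $\lceil\Theta_R\rceil-\Sigma\le-\lfloor\Gamma_R\rfloor$. Since $h(\Sigma)\subset\partial V\cup T$, functoriality factors (5) as
$$\mathcal G_V\to\underline{\mathcal G}_V\to Rh_*\mathcal O_R(\lceil\Theta_R\rceil-\Sigma)\to Rh_*\mathcal O_R(-\lfloor\Gamma_R\rfloor).$$
This verifies (ii).

*Step 2: $X$ is normal and $D$ is $\mathbb Q$-Cartier.* Take a local index one cover $\rho$ of $D$, and let $\hat Z$ be the preimage of $Z$. The sheaf $\mathcal E_Z$ is the Galois invariant part of $\rho_*\mathcal E_{\hat Z}$. By Step 1 we have maps
$$\mathcal E_Z\to\underline{\mathcal E}_Z\to\rho_*\underline{\mathcal E}_{\hat Z}\simeq\rho_*\mathcal E_{\hat Z}.$$
Averaging over the Galois group verifies (i).

*Step 3: $X$ is normal.* Apply (T3) to $\Theta$, obtaining $\pi:Y\to X$. Let $Z_Y$ be the closure of $Z\setminus T$. Since $\pi$ is an isomorphism outside $T$, descent and Step 2 give
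$$\underline{\mathcal E}_Z\simeq R\pi_*\underline{\mathcal E}_{Z_Y}\simeq R\pi_*\bigl(\mathcal O(D_Y)/\mathcal I_{Z_Y}\bigr).$$
This complex has no higher cohomology sheaves, by Lemma 4.1(a) applied over $X$ with $\Gamma=\Delta_Y-\Theta_Y$.

*Step 4: the general case.* By Step 3, $\mathcal G_{\bar V}\simeq\underline{\mathcal G}_{\bar V}$ on $\bar X$. The composite
$$\mathcal G_V\to\underline{\mathcal G}_V\to\nu_*\underline{\mathcal G}_{\bar V}\simeq\nu_*\mathcal G_{\bar V}\xrightarrow{\ \operatorname{av}\ }\mathcal G_V$$
is the identity. This verifies (ii). ∎

**Proposition 7.2.** *Let $(X,\Delta)\to\operatorname{Spec}A$ be an affine family of slc pairs with rational coefficients, where $A$ is local Artinian. Let $\mathcal F$ be a line bundle on $X^\circ$ such that*
$$\mathcal F^{\otimes N}\cong\omega_{X^\circ/A}^{\otimes N}(N\Theta),$$
*where $N\ge2$, $\Theta=\sum\theta_iD_i$, $0\le\theta_i\le a_i$ and $N\theta_i\in\mathbb Z$. Suppose that $j_*\mathcal F$ commutes with base change outside a closed set of codimension $\ge3$. Then $j_*\mathcal F\to j_*\mathcal F_0$ is surjective.*

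*Proof.* Put $\mathcal L=\omega_{X^\circ/A}\otimes\mathcal F^{-1}$, $G=j_*\mathcal L$ and $G_0=j_*\mathcal L_0$.

Outside a closed set of codimension $\ge3$, both $X_0$ and $j_*\mathcal F_0$ are Cohen–Macaulay, and $j_*\mathcal F$ commutes with base change. On that open set, Cohen–Macaulay duality shows that $G=\mathcal Hom(j_*\mathcal F,\omega_{X/A})$ is flat over $A$, with fibre $G_0$.

The isomorphism $\mathcal L^{\otimes N}\cong\mathcal O(-N\Theta)$ defines cyclic covers and a finite map
$$\tilde X_0=\operatorname{Spec}\bigoplus_{k=0}^{N-1}j_*\mathcal L_0^{\otimes k}\longrightarrow\tilde X=\operatorname{Spec}\bigoplus_{k=0}^{N-1}j_*\mathcal L^{\otimes k}.$$
This map is bijective. Indeed, after henselizing $X$ at a closed point $x$, the points over $x$ correspond to primitive idempotents. Both algebras are direct images from $X^\circ$, where they differ only by nilpotents. So they have the same idempotents.

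The two covers therefore have the same Du Bois complex. By Theorem 7.1, its weight one part is $G_0$. Hence (4) shows that
$$H^{n-1}_x(G)\longrightarrow H^{n-1}_x(G_0)\quad\text{is surjective}.\tag{6}$$

For a finite $A$-module $M$, put $\Phi^i(M)=H^i_x(G\otimes_AM)$. Sheaves supported in dimension $\le n-3$ have no local cohomology in degrees $\ge n-2$. It follows that $\Phi^{n-1}(\mathbb C)=H^{n-1}_x(G_0)$. It also follows that every short exact sequence $0\to M'\to M\to M''\to0$ gives an exact sequence
$$\Phi^{n-1}(M')\to\Phi^{n-1}(M)\to\Phi^{n-1}(M'')\to\Phi^n(M')\to\Phi^n(M)\to\Phi^n(M'')\to0 .$$
By (6) and (T6), $\Phi^{n-1}$ preserves surjections. Therefore $\Phi^n$ is exact.

Write $M^\vee=\operatorname{Hom}_{\mathbb C}(M,\mathbb C)$. The absolute dualizing sheaf of $X$ is $\omega_X=j_*(\omega_{X^\circ/A}\otimes_AA^\vee)$. By local duality at every closed point, the functor
$$M\longmapsto\mathcal Hom(G\otimes_AM,\omega_X)=j_*(\mathcal F\otimes_AM^\vee)$$
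is exact. Applying it to the injection $\mathbb C\hookrightarrow A^\vee$ gives the required surjection. ∎

### Proof of Theorem D

By Lemma 2.1, we may assume that $S=\operatorname{Spec}A$, with $(A,\mathfrak m)$ local Artinian. We may also assume that $X$ is affine, that $X^\circ\subset U=X\setminus Z$, and that $\omega_{X_0}^{[N]}(N\Delta_0)$ is trivial for some $N\ge2$ divisible by $q$.

By hypothesis, $\mathcal M=\omega_{X/A}^{[N]}(N\Delta)|_U$ is a line bundle that is trivial on $U_0$. Its class therefore comes from
$$H^1(U,1+\mathfrak m\mathcal O_U)\cong H^1(U,\mathfrak m\mathcal O_U),$$
where the isomorphism is given by the logarithm. This group is divisible. Hence $\mathcal M\cong\mathcal P^{\otimes N}$ for some line bundle $\mathcal P$ on $U$ that is trivial on $U_0$.

Apply Proposition 7.2 to $\mathcal P$, with $\Theta=\Delta$. A trivializing section of $\mathcal P_0$ lifts, so $\mathcal P$ is trivial. Thus $\mathcal M$ is trivial.

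Now let $m\in q\mathbb Z$, and put $\mathcal F=\omega_{X^\circ/A}^{\otimes m}(m\Delta)$. On $X^\circ$ we have
$$\mathcal F^{\otimes N}\cong\mathcal M^{\otimes m}\cong\mathcal M=\omega_{X^\circ/A}^{\otimes N}(N\Delta).$$
Proposition 7.2, again with $\Theta=\Delta$, shows that $j_*\mathcal F\to j_*\mathcal F_0$ is onto. Lemma 2.1 completes the proof. ∎

## References

- **[ABIP]** K. Ascher, D. Bejleri, G. Inchiostro, Z. Patakfalvi, *Wall crossing for moduli of stable log pairs*, arXiv:2108.07402.
- **[Amb03]** F. Ambro, *Quasi-log varieties*, Proc. Steklov Inst. Math. 240 (2003).
- **[Fuj14]** O. Fujino, *Fundamental theorems for semi log canonical pairs*, Algebr. Geom. 1 (2014); arXiv:1202.5365.
- **[Fuj17]** O. Fujino, *Foundations of the minimal model program*, MSJ Memoirs 35, 2017.
- **[HH20]** K. Hashizume, Z.-Y. Hu, *On minimal model theory for log abundant lc pairs*, J. Reine Angew. Math. 767 (2020); arXiv:1906.00769.
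- **[HJ14]** A. Huber, C. Jörder, *Differential forms in the h-topology*, Algebr. Geom. 1 (2014).
- **[HL26]** Z. Hu, K. Liu, *Invariance of log plurigenera in families of compact Kähler manifolds*, arXiv:2611.34933.
- **[HMX13]** C. Hacon, J. McKernan, C. Xu, *On the birational automorphisms of varieties of general type*, Ann. of Math. 177 (2013).
- **[HX13]** C. Hacon, C. Xu, *Existence of log canonical closures*, Invent. Math. 192 (2013).
- **[KK10]** J. Kollár, S. Kovács, *Log canonical singularities are Du Bois*, J. Amer. Math. Soc. 23 (2010).
- **[KK23]** J. Kollár, S. Kovács, *KSB stability is automatic in codimension ≥ 3*, arXiv:2304.09009.
- **[KM98]** J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge Univ. Press, 1998.
- **[Kol86]** J. Kollár, *Higher direct images of dualizing sheaves II*, Ann. of Math. 124 (1986).
- **[Kol13]** J. Kollár, *Singularities of the minimal model program*, Cambridge Univ. Press, 2013.
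- **[Kol16]** J. Kollár, *Sources of log canonical centers*, arXiv:1107.2863.
- **[Kol18a]** J. Kollár, *Log-plurigenera in stable families*, arXiv:1801.05414.
- **[Kol18b]** J. Kollár, *Log-plurigenera in stable families of surfaces*, arXiv:1803.08487.
- **[Kol23]** J. Kollár, *Families of varieties of general type*, Cambridge Univ. Press, 2023.
- **[MSS17]** L. Ma, K. Schwede, K. Shimomoto, *Local cohomology of Du Bois singularities and applications to families*, Compos. Math. 153 (2017); arXiv:1605.02755.
- **[MZ]** F. Meng, Z. Zhuang, *MMP for locally stable families and wall crossing for moduli of stable pairs*, arXiv:2311.01319.
- **[Nak86]** N. Nakayama, *Invariance of the plurigenera of algebraic varieties under minimal model conjectures*, Topology 25 (1986).
- **[Siu98]** Y.-T. Siu, *Invariance of plurigenera*, Invent. Math. 134 (1998).
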